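# Large deviations for reflected diffusions in domains with corners, and the Avram–Dai–Hasenbein conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sample-path large deviation principle for nondegenerate small-noise diffusions with oblique reflection in domains with corners. The coefficients are only continuous. The reflection directions need only satisfy the completely-$\mathcal S$ condition, and no uniqueness of solutions is assumed. In general the rate function is not the one given by the usual control problem. We deduce the large deviation principle for every stationary semimartingale reflecting Brownian motion with an exponential moment. Finally, we show that the conjecture of Avram, Dai and Hasenbein on these stationary laws is true in dimensions $d\le3$ and false in every dimension $d\ge4$.

## 1. Introduction

### 1.1 The problem and previous results

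Consider a diffusion in a closed domain $D\subset\mathbb R^d$ with faces $F_1,\dots,F_m$:
$$dX_t=b(X_t)\,dt+\sqrt\varepsilon\,\sigma(X_t)\,dW_t+\sum_i\gamma_i(X_t)\,dY_i(t),\qquad X_t\in D. \tag{1.1}$$
Each $Y_i$ is continuous and nondecreasing, and increases only when $X\in F_i$. One expects a large deviation principle (LDP) with speed $1/\varepsilon$. The expected rate of a path is the least energy of a control that produces it through the deterministic reflection (Skorokhod) problem.

For smooth domains this was proved by Anderson and Orey [AO] and Doss and Priouret [DP]. Kobylanski [K] extended it to Lipschitz reflection fields, using viscosity solutions. Queueing networks lead to domains with corners. There the known results use a well-behaved Skorokhod problem [D, DI]. But reflecting Brownian motion in an orthant exists as a semimartingale exactly when the reflection matrix is completely-$\mathcal S$ [RW, TW], and in this class the Skorokhod problem may have many solutions [BE].

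The central conjecture concerns stationary laws. Let $Z$ be a semimartingale reflecting Brownian motion (SRBM) in $\mathbb R^d_+$ with drift $b$, covariance $a>0$ and completely-$\mathcal S$ reflection matrix $R$. Suppose that it is positive recurrent, with stationary law $\pi$. Let $\pi^\varepsilon$ be the image of $\pi$ under $z\mapsto\varepsilon z$, and write $\|v\|^2=v\cdot a^{-1}v$. Define
$$V^0(x)=\inf\ \frac12\int_0^T\|\dot\psi-b\|^2dt .$$
The infimum is over $T>0$ and $\psi\in H^1$ with $\psi(0)=0$ such that some solution $z=\psi+Ry$ of the Skorokhod problem has $z(T)=x$.

**Conjecture** (Avram, Dai and Hasenbein [ADH]; see also [LH, Conjecture 3]). *The laws $\pi^\varepsilon$ satisfy the LDP with rate function $V^0$.*

Majewski [M] proved this for $M$-matrices, and Dupuis and Ramanan [DR] for a generalization of that class. For $d=2$, sharp tail asymptotics have been obtained by complex analysis [DM, FK]. For $d=3$ the variational problem has been studied without the LDP being known [LH]. To my knowledge, no LDP with any rate function was known for general completely-$\mathcal S$ reflection, either for paths or for stationary laws.

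### 1.2 Setting

A *cone datum* $(C,\gamma,b,a)$ consists of

- a cone $C=\{z:n_i\cdot z\ge0,\ i\in I\}$ with nonempty interior, given by finitely many unit vectors $n_i$, none redundant ($I=\emptyset$ is allowed);
- vectors $\gamma_i$ $(i\in I)$ and $b$, and a positive definite matrix $a$.

A set $J\subset I$ is *active* if it equals $I(z)=\{i:n_i\cdot z=0\}$ for some $z\in C$. We always require:

**(S)** For each nonempty active $J$, some positive combination of $(\gamma_i)_{i\in J}$ has positive inner product with every $n_i$, $i\in J$. Also, some positive combination $\nu_J$ of $(n_i)_{i\in J}$ has positive inner product with every $\gamma_i$, $i\in J$.

For the orthant, (S) says exactly that the matrix $R$ with columns $\gamma_i$ is completely-$\mathcal S$. The SRBM of the datum is the solution of (1.1) in $C$ with these constant coefficients, $\sigma\sigma^T=a$ and $\varepsilon=1$. Its law from $z$ is denoted by $\mathbb P_z$.

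In (1.1), let $b,\sigma,\gamma_i$ be continuous and let $a=\sigma\sigma^T$ be positive definite. The faces are closed, and we put $I(x)=\{i:x\in F_i\}$. We assume:

**(H1)** For each $x\in D$ there is a cone $C_x$, with faces indexed by $I(x)$, such that $(C_x,\gamma(x),b(x),a(x))$ is a cone datum. There is also a local $C^2$ diffeomorphism $\Phi$, with $\Phi(x)=0$ and $\Phi'(x)=\mathrm{Id}$, that carries $D$ and its faces near $x$ onto $C_x$ and its faces near $0$.

**(H2)** Either $D$ is compact, or $D$ is a polyhedral cone, the $\gamma_i$ are constant, and $b,\sigma$ are bounded.

The geometric part of (H1) holds for convex polyhedra, simple or not, and for transversal intersections of $C^2$ domains.

Let $E_x$ be the largest linear subspace of $C_x$. If a path $\phi$ in $D$ is differentiable at an interior time $t$, then $\dot\phi_t\in E_{\phi_t}$. Let $Z^x$ be the SRBM of the datum at $x$, started at $0$. For $v\in E_x$ define
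$$L(x,v)=\lim_{\delta\downarrow0}\,\liminf_{t\to\infty}\,-\frac1t\log\mathbb P\big(|Z^x_t-tv|<\delta t\big). \tag{1.2}$$
Proposition 3.2 shows that $\limsup$ gives the same value. Put
$$\mathcal I_T(\phi)=\int_0^TL(\phi_t,\dot\phi_t)\,dt\quad\text{if }\phi\in H^1,\qquad \mathcal I_T(\phi)=\infty\quad\text{otherwise}.$$
The usual control problem corresponds instead to the Lagrangian
$$L^0(x,v)=\min_{y\ge0}\ \tfrac12\Big\|v-b(x)-\sum_{i\in I(x)}y_i\gamma_i(x)\Big\|^2,$$
where the norm is defined by $a(x)$.

### 1.3 Results

**Theorem 1.** *Assume (H1) and (H2). Let $X^\varepsilon$ be any weak solutions of (1.1). Suppose that $X^\varepsilon_0$ satisfies the LDP with a good rate function $U$, as is the case for convergent deterministic starting points. Then $X^\varepsilon$ satisfies the LDP in $C([0,T];D)$ with good rate function $U(\phi_0)+\mathcal I_T(\phi)$. The same statement holds along any sequence $\varepsilon_k\to0$.*

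We always have $L\ge L^0$. Equality holds in the interior and on the smooth part of the boundary (Lemma 6.1). It can fail at a corner, already in the plane (Remark 7.1).

**Theorem 2.** *Let $\pi$ be a stationary law of the SRBM of a cone datum. Then $\pi^\varepsilon$ satisfies an LDP with a good rate function if and only if $\int e^{c|z|}d\pi<\infty$ for some $c>0$. In that case the rate function is*
$$V(x)=\inf\{\mathcal I_T(\phi):T>0,\ \phi_0=0,\ \phi_T=x\}.$$

**Theorem 3.** *(a) For $d\le3$ the conjecture holds for every positive recurrent SRBM.*

*(b) It fails for every $d\ge4$. For $d=4$, take $a=\mathrm{Id}$ and*
$$b=-\begin{pmatrix}1\\4\\4\\4\end{pmatrix},\qquad R=\begin{pmatrix}1&0&3&0\\3&1&0&0\\0&3&1&0\\1&0&3&1\end{pmatrix}. \tag{1.3}$$
*All principal minors of $R$ are positive, the SRBM is positive recurrent, and $\pi$ has an exponential moment. However, $V^0(e_4)\le3$ and $V(e_4)\ge16/5$.*

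These results have three limitations. Unlike [K], Theorem 1 needs nondegenerate noise. At a general corner we have no closed formula for $L$. Stationary laws with no exponential moment, which can occur only for $d\ge4$ in the orthant, are not treated.

### 1.4 Quoted results and method

A *fluid path* is a solution of the Skorokhod problem with input $bt$, from any starting point. The data are *fluid stable* if all fluid paths tend to $0$. Besides textbook results, we use the following.

- **(F1)** For a cone datum, the SRBM exists from every point, is unique in law, and is strong Markov [DW, TW].
- **(F2)** In the orthant, $\int_0^\infty\mathbf 1\{Z_j=0\}\,dY_i=0$ almost surely for $j\ne i$ [RW].
- **(F3)** In the orthant, fluid stability implies positive recurrence [DuW] and an exponential moment for $\pi$ [BL].
- **(F4)** In the orthant, positive recurrence implies that $R$ is invertible and $R^{-1}b<0$. For $d\le3$ it implies fluid stability. See [BDH], which builds on work of El Kharroubi, Ben Tahar and Yaacoubi. (The case $d\le2$ follows from $d=3$ by appending independent stable coordinates.)

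Defining local rates through tangent models is an idea of Dupuis and Ellis [DE] for lattice queueing models; see also [IR]. A lattice walk can be steered exactly to a prescribed state, whereas a diffusion cannot. Moreover, Girsanov's theorem cannot change reflection directions or covariances.

We overcome both difficulties with one estimate, Proposition 3.1. It says that the logarithmic transform of the SRBM semigroup is Lipschitz at large scales, uniformly in time and up to the corners. It is modelled on the passage from time regularity to space regularity for coercive Hamilton–Jacobi equations.

## 2. Perturbed Skorokhod problems

Fix a cone datum throughout Sections 2 and 3. For active $J$ and $r>0$ put
$$C_J=\{n_i\cdot z\ge0,\ i\in J\},\qquad E_J=\{n_i\cdot z=0,\ i\in J\},\qquad C^r=\{n_i\cdot z\ge r,\ i\in I\},$$
and let $E=E_I$. Active sets of $C_J$ are active for $C$: add a large multiple of a point of $C$ whose active set is $J$. So $C_J$ also carries a cone datum.

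Fix $w\in C^2$. Normalize $|\nu_J|=1$, and fix $\kappa_0\in(0,1]$ with $\nu_J\cdot\gamma_i\ge2\kappa_0$ for all active $J$ and $i\in J$.

Let $0\le\kappa\le\kappa_0$, and let $\psi$ be continuous with $\psi(0)=0$. A *$\kappa$-solution with input $\psi$* is a continuous pair $(z,y)$ with the following properties. The path $z$ stays in $C$. Each $y_i$ is nondecreasing from $0$ and increases only when $n_i\cdot z=0$. Over every time interval the increments satisfy
$$\Big|\Delta z-\Delta\psi-\sum_i\gamma_i\Delta y_i\Big|\le\kappa\sum_i\Delta y_i. \tag{2.1}$$
Thus $0$-solutions are the solutions of the Skorokhod problem. The notion is preserved by uniform limits and by separate rescalings of space and time. On an interval where only faces in an active set $J$ are visited,
$$\nu_J\cdot\Delta z\ge\nu_J\cdot\Delta\psi+\kappa_0\sum_i\Delta y_i. \tag{2.2}$$

**Lemma 2.1 (recentring).** *Any sequence $z_k\in C$ has a subsequence for which there are an active $J$ and $\xi_k\in E_J$ such that $z_k-\xi_k$ converges and $n_i\cdot z_k\to\infty$ for $i\notin J$.*

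*Proof.* Arrange that each $n_i\cdot z_k$ converges in $[0,\infty]$, and let $J$ index the finite limits. Let $\xi_k$ be the orthogonal projection of $z_k$ on $E_J$. Then $z_k-\xi_k$ is a linear function of $(n_i\cdot z_k)_{i\in J}$, so it converges. For large $k$ we have $\xi_k\in C$ and $I(\xi_k)=J$. ∎

The next lemma is the oscillation inequality of [BE, DW, KW]. We prove the version we need.

**Lemma 2.2.** *There is $A_0$ such that every $\kappa_0$-solution on $[0,\tau]$ satisfies*
$$\sup|z-z(0)|+\sum_iy_i(\tau)\le A_0\sup|\psi|.$$

*Proof.* We use induction on $|I|$; the case $I=\emptyset$ is trivial. By scaling and (2.1), it suffices to bound $\sum y_i(\tau)$ when $\sup|\psi|\le1$. Let $A'$ work for all $C_J$ with $J\neq I$ active. By Lemma 2.1 there is $M$ with this property: if $z\in C$ and $\nu_I\cdot z\ge M$, then some active $J\ne I$ has $n_i\cdot z>2A'+1$ for all $i\notin J$.

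Let $s$ be the first time at which $\nu_I\cdot z\ge M$, or $\tau$ if there is none. By (2.2), $\sum y_i(s)\le(M+1)/\kappa_0$. After $s$, and while within $2A'+1$ of $z(s)$, the path is a $\kappa_0$-solution in some $C_J$, $J\ne I$, with input bounded by $2$. It therefore stays within $2A'$ of $z(s)$ up to time $\tau$, and $\sum y_i$ grows by at most $2A'$. ∎

Applying Lemma 2.2 on subintervals gives the following **compactness property**. If the inputs of a sequence of $\kappa$-solutions converge uniformly, then after recentring a subsequence converges uniformly to a $\kappa$-solution in some $C_J$.

**Lemma 2.3 (straight lines).** *Given $M,r,\delta>0$, there is $\eta>0$ with the following property. Let $z$ be a $\kappa_0$-solution on $[0,\tau]$, $\tau\le1$. Suppose that $|v|\le M$, $z(0)+v\in C^r$ and $\sup|\psi(t)-tv|\le\eta$. Then $\sup|z(t)-z(0)-tv|\le\delta$.*

*Proof.* Otherwise compactness gives a $\kappa_0$-solution in some $C_J$ with input $tv$, with $z(0)+v$ interior, and with $y\not\equiv0$. Rename this cone $C$. The solution is Lipschitz by Lemma 2.2.

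We have $n_i\cdot v>0$ for $i\in I(z(0))$, and $I(z(t))\subset I(z(0))$ for small $t$. Suppose $z$ is differentiable at such a $t>0$ and $J'=I(z(t))\ne\emptyset$. Then $\nu_{J'}\cdot z$ has a minimum at $t$, whereas (2.2) gives $\nu_{J'}\cdot\dot z(t)\ge\nu_{J'}\cdot v>0$. So $z(t)$ is interior for almost all small $t$, and $y=0$ near time $0$. Since $z(0)+tv$ is interior for $0<t\le1$, $y$ cannot start to increase later. This is a contradiction. ∎

A *$\kappa$-process* is an adapted $\kappa$-solution $X$ whose input is $\int_0^tb_s\,ds+M_t$. Here $M$ is a continuous martingale with bracket $\int_0^ta_s\,ds$, and $|b_s-b|\le\kappa$, $|a_s-a|\le\kappa$. Lemma 2.2 and the exponential martingale inequality give, for every $K$,
$$\mathbb E\exp\Big(K\sup_{s\le t}|X_s-X_0|\Big)\le e^{A_K(1+t)}. \tag{2.3}$$

Given the past, the regular conditional law of the future of a $\kappa$-process is almost surely that of a $\kappa$-process. The same is true of weak solutions of (1.1). So estimates that hold for all such processes can be iterated, with no Markov property.

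**Lemma 2.4** (compare [KW]). *Let $X^k$ be $\kappa_k$-processes started at $z_k$, where $\kappa_k\to0$ and $z_k-\xi_k\to z$ as in Lemma 2.1. Then $X^k-\xi_k$ converges in law to the SRBM in $C_J$ started at $z$.*

*Proof.* The inputs are tight. By Lemma 2.2, so are $(X^k-\xi_k,Y^k)$. Every joint limit is a $0$-solution in $C_J$. By uniform integrability, its input minus $bt$ is a martingale with bracket $at$ in the joint filtration. So the limit is an SRBM, and (F1) identifies its law. ∎

## 3. Three estimates in a cone

Let $Z$ be the SRBM. For a Lipschitz function $u$ on $\mathbb R^d$, put
$$u_t(z)=\log\mathbb E_z\,e^{u(Z_t)}.$$

**Proposition 3.1.** *There are constants $A_K$ and $B_N$, with $B_N$ independent of $K$, such that for all $K$-Lipschitz $u$, all $s,t\ge0$ and all $z,z'\in C$:*

*(a) $|u_t(z)-u_s(z')|\le A_K(1+|t-s|+|z-z'|)$;*

*(b) $u_t(z)\le u_{t+s}(z')+A_K+B_N(1+s)$ whenever $|z-z'|\le Ns$.*

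*Proof.* Constants written $A$ or $A'$ depend only on $K$ and the datum. Constants written $A(r)$ may also depend on $r$.

*Step 1: time regularity.* By (2.3) and Jensen's inequality, $|u_s-u|\le A(1+s)$. Since $e^{u_{t+s}(z)}=\mathbb E_ze^{u_s(Z_t)}$, it follows that
$$|u_{t+s}-u_t|\le A(1+s). \tag{3.1}$$

*Step 2: the interior.* Until it meets the boundary, $Z$ is a Brownian motion with drift. Hence $f(t,z)=e^{u_t(z)}$ is a positive solution of $\partial_tf=\frac12\operatorname{tr}(a\nabla^2f)+b\cdot\nabla f$ on $(0,\infty)\times\operatorname{int}C$. The set $C^r$ is convex, so the interior parabolic Harnack inequality gives
$$u_t(z)\le u_{t+1}(z')+B(r,N)\qquad(t\ge1,\ z,z'\in C^r,\ |z-z'|\le N). \tag{3.2}$$
The constant $B(r,N)$ does not depend on $u$ or $K$.

With (3.1), this gives $|u_t(z)-u_t(z')|\le A+B(r,N)$ for such $z,z'$ and all $t\ge0$. Now let $r\le1$ and let $z,z'\in C^r$ be arbitrary. Go from $z$ to $z+w$, then to $z'+w$ by steps of length at most one in $C^1$, and then to $z'$. We obtain
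$$|u_t(z)-u_t(z')|\le A(r)+A|z-z'|\qquad(z,z'\in C^r). \tag{3.3}$$
The slope $A$ does not depend on $r$. This is essential in Step 4.

*Step 3: leaving the boundary.* Let $r\le1$. The input of $r^{-1}Z_{r^2t}$ is a Brownian motion with covariance $a$ and drift $rb$. Apply Lemma 2.3 to this process with $v=w$ and $\delta=1$. There is $c>0$, independent of $z$ and $r$, such that
$$\mathbb P_z\big(|Z_{r^2}-z-rw|\le r\big)\ge c. \tag{3.4}$$
On this event $Z_{r^2}\in C^r$. So the hitting time $\tau_r$ of $C^r$ satisfies $\mathbb P_z(\tau_r>kr^2)\le(1-c)^k$.

*Step 4: comparison of $z$ with $z+w$.* Using (3.4) with $r=1$, then (3.3) and (3.1), we get $u_t(z)\ge u_t(z+w)-A$.

For the converse, let $\tau=\tau_r\wedge t$. We have
$$u_{t-\tau}(Z_\tau)\le u_t(z+w)+A(r)+A\big(\tau+|Z_\tau-z|\big).$$
If $\tau_r\le t$, this follows from (3.3) and (3.1). Otherwise $t-\tau=0$, and it follows from the Lipschitz property of $u$ and (3.1). Now use the strong Markov property, split according to the integer part of $\tau_r$, and apply Cauchy–Schwarz and (2.3):
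$$e^{u_t(z)-u_t(z+w)}\le e^{A(r)}\,\mathbb E_ze^{A(\tau+|Z_\tau-z|)}\le e^{A(r)}\sum_{k\ge0}e^{A'(k+1)}\,\mathbb P_z(\tau_r\ge k)^{1/2}.$$
Since $A'$ does not depend on $r$, Step 3 lets us fix $r$ so small that the series is bounded uniformly in $z$. Hence $|u_t(z)-u_t(z+w)|\le A$. Together with (3.3) for $r=1$ and (3.1), this proves (a).

For (b), apply (3.2) $\lceil s\rceil$ times along a segment in $C^1$:
$$u_{t+1}(z+w)\le u_{t+1+\lceil s\rceil}(z'+w)+\lceil s\rceil B(1,N).$$
Then use (a) at both ends. ∎

For $v\in E$, write $L(v)$ and $L^0(v)$ for the two Lagrangians at the vertex of $C$. The dynamics of $Z$ are invariant under translations in $E$.

**Proposition 3.2.** *Let $v\in E$.*

*(a) $L^0(v)\le L(v)\le\frac12\|v-b\|^2$.*

*(b) For every $\eta>0$ there is $\rho<\infty$ such that*
$$\liminf_{t\to\infty}\frac1t\log\mathbb P_0(|Z_t-tv|\le\rho)\ge-L(v)-\eta .$$

*Proof.* (a) Suppose $|Z_t-tv|<\delta t$. Then the input at time $t$, divided by $t$, is within $\delta$ of the set $\{v-\sum y_i\gamma_i:y\ge0\}$. The Gaussian tail bound gives $L\ge L^0$. For the other inequality, apply Lemma 2.3 to $s\mapsto Z_{ts}/t$ with velocity $v+\theta w$. Use Schilder's theorem and let $\theta\downarrow0$.

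(b) Write $L=L(v)$ and $N=1+|v|$. Choose $\theta>0$ with $B_N\theta\le\eta$, and then put $K=(L+5\eta)/\theta$. By (1.2), there are arbitrarily large $T$ with
$$\mathbb P_0(|Z_T-Tv|<\eta T/K)\ge e^{-(L+\eta)T}.$$
For $u=-K|\cdot-Tv|$ this gives $u_T(0)\ge-(L+2\eta)T$.

Let $T'=(1+\theta)T$, and let $z\in C$ with $|z|\le\theta T$. By translation invariance and Proposition 3.1(b),
$$\mathbb E_ze^{-K|Z_{T'}-T'v|}=e^{u_{T'}(z-\theta Tv)}\ge e^{-(L+3\eta)T-A_K-B_N}.$$
The event $\{|Z_{T'}-T'v|>\theta T\}$ contributes at most $e^{-(L+5\eta)T}$. So we can fix $T$ such that
$$\inf_{z\in C,\ |z|\le\theta T}\mathbb P_z\big(|Z_{T'}-T'v|\le\theta T\big)\ge e^{-(L+4\eta)T}.$$
Iterating gives $\mathbb P_0(|Z_{nT'}-nT'v|\le\theta T)\ge e^{-(L+4\eta)nT'}$. By (2.3), in a further time at most $T'$ the process moves at most a fixed distance with probability at least $1/2$. This proves (b) with $4\eta$ in place of $\eta$. ∎

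**Proposition 3.3 (stability for all times).** *Given $K,\eta>0$, there are $\kappa>0$ and $A<\infty$ such that*
$$\big|\log\mathbb E\,e^{u(X_t)}-u_t(z)\big|\le\eta t+A$$
*for all $K$-Lipschitz $u$, all $t\ge0$, all $z\in C$ and all $\kappa$-processes $X$ started at $z$.*

*Proof.* Take $A_K$ from Proposition 3.1 and put $T=(A_K+1)/\eta$. We claim that for small $\kappa$,
$$\big|\log\mathbb E\,e^{g(X_T)}-\log\mathbb E_ze^{g(Z_T)}\big|\le1 \tag{3.5}$$
for all $A_K$-Lipschitz $g$, all $z$, and all $\kappa$-processes started at $z$.

If not, take counterexamples $g_k,z_k,X^k$ with $\kappa_k\to0$, normalized by $g_k(z_k)=0$. Recentre by Lemma 2.1, and arrange that $g_k(\cdot+\xi_k)$ converges locally uniformly. By Lemma 2.4 and (2.3), both expectations converge to the same positive finite number. This contradiction proves (3.5).

For each $s$, the function $g(z)=\inf_{z'\in C}(u_s(z')+A_K|z-z'|)$ is $A_K$-Lipschitz. By Proposition 3.1(a), it satisfies $g\le u_s\le g+A_K$ on $C$. So (3.5) gives
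$$\Big|\log\mathbb E\big[e^{u_s(X_{(k+1)T})}\mid\mathcal F_{kT}\big]-u_{s+T}(X_{kT})\Big|\le A_K+1=\eta T.$$
Hence consecutive terms of the sequence $\log\mathbb E\exp u_{(n-k)T}(X_{kT})$, $0\le k\le n$, differ by at most $\eta T$. This proves the proposition for $t=nT$. Other times follow from (2.3) and (3.1). ∎

## 4. Proof of Theorem 1

### 4.1 Localization

Fix $x\in D$, its chart $\Phi$, and $0<\kappa\le\kappa_0$, where $\kappa_0$ belongs to the datum at $x$. By Itô's formula and continuity of the coefficients, there is a ball $O=O(x,\kappa)$ centred at $x$ with two properties. First, $\Phi$ distorts distances on $\overline O$ by a factor at most $2$. Second, for small $\varepsilon$ and any solution $X$ started in $O$, the process
$$\widetilde X_t=\varepsilon^{-1}\Phi(X_{\varepsilon t})$$
is a $\kappa$-process for the datum at $x$ until $X$ leaves $O$. After that time we continue $\widetilde X$ as an SRBM.

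There are $r_0,c,A>0$ such that, for small $\varepsilon$, every solution satisfies
$$\mathbb P\Big(\sup_{s\le h}|X_s-X_0|\ge r\Big)\le2d\,e^{-cr^2/(\varepsilon h)}\qquad(Ah\le r\le r_0). \tag{4.1}$$
To see this, use Lemma 2.2, directly if $D$ is a cone and in finitely many charts if $D$ is compact. A displacement $r$ forces the input to move by a fixed multiple of $r$. The drift accounts for at most half of this, and the martingale part has bracket $O(\varepsilon h)$.

Let $\omega_X$ be the modulus of continuity on $[0,T]$. By (4.1), for every $r>0$,
$$\lim_{h\downarrow0}\limsup_{\varepsilon\to0}\varepsilon\log\mathbb P(\omega_{X^\varepsilon}(h)>r)=-\infty. \tag{4.2}$$
By Arzelà–Ascoli, $X^\varepsilon$ is exponentially tight along every sequence $\varepsilon_k\to0$.

We also check that $L$ is Borel. Let $x'\to x$ with $I(x')=I(x)$. Then $\Phi'(x')Z^{x'}$ is a $\kappa$-process in $C_x$ with $\kappa\to0$. By Lemma 2.4, the law of $Z^x$ is therefore continuous on each set $\{x:I(x)=J\}$. By Proposition 3.2(b), we may restrict $t$ to the integers in (1.2), and measurability follows.

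Below, infima and suprema over $X_0$ range over all weak solutions with a deterministic starting point in the indicated set.

**Lemma 4.1 (steering).** *For each compact $D_0\subset D$ there are $A_1,r_1>0$ such that, for $y\in D_0$, $0<r\le r_1$ and $h,\delta>0$,*
$$\liminf_{\varepsilon\to0}\ \varepsilon\log\inf_{|X_0-y|\le r}\mathbb P(|X_h-y|<\delta)\ge-A_1(h+r^2/h).$$

*Proof.* By a finite covering, we may assume that $X_0$ and $y$ are within $\varrho/10$ of a point $x$, where $\varrho$ is the radius of $O=O(x,\kappa_0)$. Put $\delta'=\min(r,\delta,\varrho)/10$, and choose $\zeta\in\operatorname{int}C_x$ within $\delta'$ of $\Phi(y)$.

By Girsanov's theorem there is a measure $\mathbb Q$ under which the input of $\Phi(X)$ has constant drift $(\zeta-\Phi(X_0))/h$, until time $h$ or the exit from $O$. Its relative entropy satisfies $\operatorname{Ent}(\mathbb Q|\mathbb P)\le A_1(h+r^2/h)/\varepsilon$.

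The martingale part tends to $0$ in $\mathbb Q$-probability, uniformly over solutions. By Lemma 2.3, with $\mathbb Q$-probability tending to one, $\Phi(X)$ stays within $\delta'$ of the linear path from $\Phi(X_0)$ to $\zeta$. In that case $X$ does not leave $O$, and $|X_h-y|<\delta$. Conclude with the entropy inequality
$$\log\mathbb P(G)\ge-\frac{\operatorname{Ent}(\mathbb Q|\mathbb P)+\log2}{\mathbb Q(G)}.\qquad∎$$

### 4.2 Short-time costs

Define
$$S_h^-(x,y)=\sup_{\delta>0}\ \liminf_{\varepsilon\to0}\ \inf_{|X_0-x|<\delta}\ -\varepsilon\log\mathbb P(|X_h-y|<\delta),$$
$$S_h^+(x,y)=\sup_{\delta>0}\ \inf_{\delta'>0}\ \limsup_{\varepsilon\to0}\ \sup_{|X_0-x|<\delta'}\ -\varepsilon\log\mathbb P(|X_h-y|<\delta),$$
with the conventions $\inf\emptyset=\infty$ and $\sup\emptyset=0$. For $y\in D_0$ and $|x-y|<\min(r_0,r_1)$, (4.1) and Lemma 4.1 give
$$S_h^-(x,y)\ge c\frac{|x-y|^2}h-Ah,\qquad S_h^+(x,y)\le A_1\Big(h+\frac{|x-y|^2}h\Big). \tag{4.3}$$

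**Lemma 4.2.** *Let $v\in E_x$, and let $y_h\in D$ satisfy $y_h=x+hv+o(h)$. Then*
$$\limsup_{h\downarrow0}\frac{S_h^+(x,y_h)}h\le L(x,v)\le\liminf_{h\downarrow0}\frac{S^-_h(x,y_h)}h.$$

*Proof.* Write $L=L(x,v)$ and $Z=Z^x$. Fix $\theta,\eta\in(0,1)$ and put $K=(L+3)/\theta$. Take $\kappa$ from Proposition 3.3 and let $O=O(x,\kappa)$.

By (4.1), a solution started near $x$ leaves $O$ before time $h$ with probability at most $2d\,e^{-c'/(\varepsilon h)}$. For small $h$ this is negligible compared with $e^{-(L+3)h/\varepsilon}$. If $|X_0-x|<\delta$, Propositions 3.3 and 3.1(a) give
$$\Big|\log\mathbb E\,e^{-K|\widetilde X_t-tv|}-\log\mathbb E\,e^{-K|Z_t-tv|}\Big|\le\eta t+A(1+\delta/\varepsilon), \tag{4.4}$$
with $A$ independent of $t,h,\delta,\varepsilon$.

*The bound on $S^-$.* Take $t=h/\varepsilon$. If $X$ stays in $O$ and $|X_h-y_h|<\delta$, then $\varepsilon|\widetilde X_t-tv|\le2\delta+o(h)$. Use Markov's inequality, (4.4), and
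$$\mathbb E\,e^{-K|Z_t-tv|}\le\mathbb P(|Z_t-tv|<\theta t)+e^{-(L+3)t}.$$
Letting $\varepsilon$, $\delta$ and $h$ tend to zero in this order, we obtain
$$\liminf_{h\downarrow0}\frac{S_h^-(x,y_h)}h\ge\liminf_{t\to\infty}-\frac1t\log\mathbb P(|Z_t-tv|<\theta t)-\eta.$$
Now let $\theta,\eta\downarrow0$.

*The bound on $S^+$.* Take $t=(1-\theta)h/\varepsilon$. By Proposition 3.2(b), $\liminf t^{-1}\log\mathbb Ee^{-K|Z_t-tv|}\ge-L$. Fix a small $h$. If $X_0$ is close enough to $x$ and $\varepsilon$ is small, (4.4) gives $\mathbb Ee^{-K|\widetilde X_t-tv|}\ge e^{-(L+2\eta)t}$.

The event $\{|\widetilde X_t-tv|\ge\theta t\}$ contributes at most $e^{-(L+3)t}$, and exit from $O$ is negligible. So with probability at least $\frac12e^{-(L+2\eta)h/\varepsilon}$, neither occurs, and then
$$|X_{(1-\theta)h}-y_h|\le3(1+|v|)\theta h.$$
Apply Lemma 4.1 during the remaining time $\theta h$. This gives
$$h^{-1}S_h^+(x,y_h)\le L+2\eta+A_1\theta\big(1+9(1+|v|)^2\big).$$
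The constant $A_1$ does not depend on $\theta$ or $\eta$, so the claim follows. ∎

### 4.3 Tubes around a path

Let $B(\phi,\delta)$ be the open ball in $C([0,T];D)$. By exponential tightness and [DZ, Theorem 4.1.11 and Lemma 1.2.18], it suffices to prove the following. For every continuous $\phi$, the upper and lower limits of $\varepsilon\log\mathbb P(X^\varepsilon\in B(\phi,\delta))$ both tend to $-U(\phi_0)-\mathcal I_T(\phi)$ as $\delta\downarrow0$.

For a partition $\Pi=(t_k)$ of $[0,T]$, put $\Sigma^\pm(\Pi)=\sum_kS^\pm_{t_{k+1}-t_k}(\phi_{t_k},\phi_{t_{k+1}})$. Successive conditioning gives
$$\lim_{\delta\downarrow0}\limsup_{\varepsilon\to0}\varepsilon\log\mathbb P(X^\varepsilon\in B(\phi,\delta))\le-U(\phi_0)-\Sigma^-(\Pi), \tag{4.5}$$
and, for every $\delta>0$,
$$\liminf_{\varepsilon\to0}\varepsilon\log\mathbb P\big(|X^\varepsilon_{t_k}-\phi_{t_k}|<\delta\text{ for all }k\big)\ge-U(\phi_0)-\Sigma^+(\Pi). \tag{4.6}$$
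For (4.6), choose the radii in the definition of $S^+$ backwards from the last interval.

If $\phi\notin H^1$, the sums $\sum|\Delta\phi|^2/\Delta t$ are unbounded over fine partitions. Then (4.3) and (4.5) give the result.

Now let $\phi\in H^1$. The function $\ell(t)=L(\phi_t,\dot\phi_t)$ is integrable by Proposition 3.2(a). Fix $\eta>0$. By Lemma 4.2 and Lebesgue's differentiation theorem, for almost every $t$ and all sufficiently small $h$,
$$S_h^+(\phi_t,\phi_{t+h})-\eta h\le\int_t^{t+h}\ell\le S_h^-(\phi_t,\phi_{t+h})+\eta h.$$
Vitali's covering theorem provides finitely many disjoint intervals of this kind, of length at most $\eta$, whose complement $N_\eta$ has measure at most $\eta$. Subdivide the gaps to get a partition $\Pi_\eta$ of mesh at most $\eta$. On the gaps use $S^-\ge0$ and the second bound in (4.3). For small $\eta$,
$$\Sigma^-(\Pi_\eta)\ge\mathcal I_T(\phi)-\eta T-\int_{N_\eta}\ell,\qquad\Sigma^+(\Pi_\eta)\le\mathcal I_T(\phi)+\eta T+A_1\int_{N_\eta}(1+|\dot\phi|^2).$$
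The error terms vanish as $\eta\downarrow0$, so (4.5) gives the upper bound.

For the lower bound, assume $U(\phi_0)<\infty$ and fix $\delta$. For small $\eta$ we have $\omega_\phi(\eta)\le\delta$. By (4.2), the event $\{\omega_{X^\varepsilon}(\eta)>\delta\}$ is then negligible compared with the event in (4.6) for $\Pi_\eta$. Outside it, the event in (4.6) implies $X^\varepsilon\in B(\phi,3\delta)$. Letting $\eta\downarrow0$ completes the proof. ∎

## 5. Proof of Theorem 2

An LDP with a good rate function gives $\pi(|z|\ge M/\varepsilon)\le e^{-1/\varepsilon}$ for some $M$ and all small $\varepsilon$. This implies an exponential moment. We prove the converse.

The process $\varepsilon Z_{t/\varepsilon}$ solves (1.1). The Lagrangian $L(x,v)$ depends on $x$ only through $J=I(x)$, and we write it $L_J(v)$. Rescaling paths shows that $V(\lambda x)=\lambda V(x)$ for $\lambda>0$. Concatenation gives
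$$V(\phi_t)-V(\phi_s)\le\int_s^tL(\phi,\dot\phi)\qquad(s<t,\ \phi\in H^1). \tag{5.1}$$
Using segments and Proposition 3.2(a), we see that $V$ is Lipschitz and $V(0)=0$.

We need one more inequality. For $v,e\in E_J$ and $p,q>1$ with $1/p+1/q=1$,
$$L_J(v+e)\le pL_J(v)+\tfrac q2\|e\|^2. \tag{5.2}$$
Indeed, if $Z$ is the SRBM in $C_J$, then $Z_t+te$ is the SRBM with drift $b+e$. By (F1), Girsanov's theorem and Hölder's inequality,
$$\mathbb P_0(|Z_t-tv|<\delta t)\le\mathbb P_0(|Z_t-t(v+e)|<\delta t)^{1/p}\,e^{(q-1)\|e\|^2t/2}.$$
This gives (5.2), since $p(q-1)=q$.

The exponential moment makes $\pi^\varepsilon$ exponentially tight. So every sequence $\varepsilon_k\to0$ has a subsequence along which the LDP holds with some good rate function $U$ [DZ, Lemma 4.1.23]. Since $\pi^\varepsilon\to\delta_0$, we have $U(0)=0$. It suffices to show that $U=V$.

Apply Theorem 1 to the stationary process. The contraction principle gives, for every $T$,
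$$U(x)=\min\{U(\phi_0)+\mathcal I_T(\phi):\phi_T=x\}.$$
In particular $U\le V$.

Fix $x$, and concatenate minimizers for $T=1$ backwards in time. This yields a path $\phi:(-\infty,0]\to C$ with $\phi_0=x$ and
$$\int_{-\infty}^0L(\phi,\dot\phi)\,dt\le U(x).$$
All its unit pieces lie in one compact level set of the rate function on paths. Hence $M=\sup_t\|\phi_t\|$ is finite.

We now dilate this path slowly so that it starts at the origin. For $\mu>0$, define $\chi$ on $(0,1/\mu]$ by
$$\chi(e^{\mu t}/\mu)=e^{\mu t}\phi_t.$$
Then $\chi(0+)=0$ and $\chi(1/\mu)=x$. At corresponding times the two paths have the same active set $J$, and $\dot\chi=\dot\phi+\mu\phi$ with $\phi\in E_J$. By (5.1), continuity of $V$ at $0$, and (5.2),
$$V(x)\le\int_{-\infty}^0e^{\mu t}L(\phi,\dot\phi+\mu\phi)\,dt\le pU(x)+\tfrac q2\mu M^2.$$
Let $\mu\downarrow0$ and then $p\downarrow1$. This gives $V\le U$. ∎

## 6. The conjecture holds for $d\le3$

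**Lemma 6.1.** *Suppose a cone datum has $|I|\le1$, or has $|I|=2$ and $\det Q>0$, where $Q_{ij}=n_i\cdot\gamma_j$. Then $L=L^0$ on $E$.*

*Proof.* Let $\bar y$ attain $L^0(v)$, and put $\beta=v-\sum\bar y_i\gamma_i$. We claim that the only $0$-solution from $0$ with input $t\beta$ is $z(t)=tv$. This is clear for $|I|\le1$.

For $I=\{1,2\}$, normalize $Q_{ii}=1$ and write $z_i=n_i\cdot z$, $\beta_i=n_i\cdot\beta$. Since $\nu_I\cdot\beta\le0$, we may assume $\beta_1\le0$. Solutions are Lipschitz. At almost every time with $z_1>0$, one of two cases holds:

- $z_2>0$, and $\dot z_1=\beta_1\le0$;
- $z_2=0$, so that $\dot y_2=-\beta_2$ and $\dot z_1=\beta_1-Q_{12}\beta_2=-\bar y_1\det Q\le0$.

Thus $z_1\equiv0$. In the same way $\dot z_2=-\bar y_2\det Q\le0$ where $z_2>0$, so $z_2\equiv0$. Since $Q$ is invertible, $y(t)=t\bar y$. This proves the claim.

By compactness, for each $\delta>0$, every $0$-solution from $0$ whose input is close enough to $t\beta$ has $|z(1)-v|<\delta$. Schilder's theorem now gives $L(v)\le\frac12\|\beta-b\|^2=L^0(v)$. The reverse inequality is Proposition 3.2(a). ∎

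For the rest of this section, the SRBM is positive recurrent in $\mathbb R^d_+$ with $d\le3$. By (F4), it is fluid stable and $R^{-1}b<0$. The next lemma is a standard degree argument from the theory of linear complementarity.

**Lemma 6.2.** *$\det R>0$.*

*Proof.* Let $\Theta(x)=x^+-Rx^-$, where $x^\pm\ge0$ are the positive and negative parts of $x$. If $J=\{i:x_i<0\}$ is nonempty, then $\nu_J\cdot\Theta(x)<0$. So $\Theta(x)\ge0$ implies $x=\Theta(x)$. Thus the positively homogeneous map $\Theta$ vanishes only at $0$ and is proper. Its degree, computed at $(1,\dots,1)$, is $1$.

If $\Theta(x)=b$, then $(z,y)=(tx^+,tx^-)$ is a fluid path, so $x^+=0$. Hence the only preimage of $b$ is $R^{-1}b<0$. Near that point $\Theta(x)=Rx$. The degree therefore equals the sign of $\det R$. ∎

*Proof of Theorem 3(a).* By (F3) and Theorem 2, the LDP holds with rate $V$. We must show that $V=V^0$.

Given $\phi\in H^1$ with $\phi_0=0$, let $\dot y(t)$ be the minimizer in $L^0(\phi_t,\dot\phi_t)$, extended by zero outside $I(\phi_t)$. Then $(\phi,y)$ solves the Skorokhod problem with input $\phi-Ry$. The energy of this input is $\int L^0\le\int L$. So $V^0\le V$.

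Conversely, let $(z,y)$ solve the Skorokhod problem with input $\psi\in H^1$. By Lemma 2.2, $z$ and $y$ are in $H^1$, and so $L^0(z,\dot z)\le\frac12\|\dot\psi-b\|^2$ almost everywhere. It suffices to prove that, almost everywhere,
$$\frac d{dt}V(z_t)\le L^0(z_t,\dot z_t). \tag{6.1}$$
Where $|I(z_t)|\le1$, this follows from (5.1) and Lemma 6.1. Where $z_t=0$, the left side vanishes.

There remains the case where $d=3$ and $z_t$ is on an open edge, say $I(z_t)=J=\{1,2\}$. Then $\dot z_t=se_3$ for some $s$. Since $V$ is Lipschitz and homogeneous, the left side of (6.1) equals $sV(e_3)$. So we need
$$V(e_3)\le\ell:=\inf_{s>0}\frac{L_J^0(se_3)}s. \tag{6.2}$$

The continuous function $s\mapsto L_J^0(se_3)$ is positive at $s=0$, because $(R^{-1}b)_3\ne0$. It is positive for $s>0$, because a zero would give a divergent fluid path. It grows quadratically, because $\nu_J\cdot e_3=0$ shows that $e_3$ is outside the cone generated by $\gamma_1,\gamma_2$. So $\ell>0$, and the infimum is attained at some $s>0$, with a minimizer $(y_1,y_2)\ge0$.

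Suppose $y_1,y_2>0$, and put $q=a^{-1}(se_3-y_1\gamma_1-y_2\gamma_2-b)$. The first-order conditions give
$$q\cdot\gamma_1=q\cdot\gamma_2=0,\qquad q_3=\ell.$$
Hence $2\ell s=q\cdot aq=\ell s-q\cdot b$, and so $q\cdot b<0$. The vector $q$ is a multiple $\lambda$ of the third row of $R^{-1}$. Since $R^{-1}b<0$, we get $\lambda>0$. By Cramer's rule,
$$0<q_3=\lambda\,\frac{\det R_{JJ}}{\det R}.$$
Lemma 6.2 now gives $\det R_{JJ}>0$.

In every case, therefore, Lemma 6.1 applies to $C_{J'}$, where $J'=\{i:y_i>0\}$. It gives $L_{J'}(se_3)\le\ell s$. The path
$$t\mapsto\eta\sum_{i\in J\setminus J'}e_i+tse_3,\qquad0<t\le1/s,$$
has active set $J'$ and action at most $\ell$. Apply (5.1) and let $\eta\downarrow0$. This proves (6.2). ∎

## 7. The conjecture fails for $d\ge4$

The disproof does not depend on Theorems 1 and 2. Take the data (1.3). Every principal minor of $R$ is $1$ or $28$. Since $R$ is nonnegative with positive diagonal, it is completely-$\mathcal S$.

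Up to relabelling, the upper $3\times3$ block is the matrix of Bernard and El Kharroubi [BE]. Under the drift $-(1,1,1)$ its fluid paths spiral outwards, although staying at the origin is also a fluid path. Our drift $b$ is stable, but the cheap control in Step 2 moves it into this unstable regime. The control problem can remain at the centre of the spiral at no further cost, while the diffusion cannot.

**Step 1: fluid stability.** Fluid paths are Lipschitz and satisfy
$$\begin{aligned}\dot z_1&=-1+\dot y_1+3\dot y_3,&\qquad\dot z_2&=-4+3\dot y_1+\dot y_2,\\ \dot z_3&=-4+3\dot y_2+\dot y_3,&\dot z_4&=-4+\dot y_1+3\dot y_3+\dot y_4.\end{aligned}$$
All statements in this step hold almost everywhere. We have $\dot y_i=0$ where $z_i>0$, and $\dot z_i=0$ where $z_i=0$. In particular $\dot y_1\le1$. So $\dot z_2\le-1$ where $z_2>0$, and $z_2$ is eventually zero.

From then on, $\dot z_3=8-9\dot y_1+\dot y_3$. Where $z_1>0$ this is positive, which forces $z_3>0$, $\dot y_3=0$ and $\dot z_1=-1$. So $z_1$ is eventually zero.

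After that, $\dot y_1+3\dot y_3=1$. Hence $\dot z_3=-1$ where $z_3>0$, and $\dot z_4=-3$ where $z_4>0$. So every fluid path reaches $0$ and stays there. By (F3), $\pi$ exists and has an exponential moment.

**Step 2: the conjectured rate.** Take
$$\psi(t)=-t(4,4,4,1),\qquad y(t)=t(1,1,1,0).$$
Then $z=\psi+Ry=3te_4$ solves the Skorokhod problem. We have $\dot\psi-b=(-3,0,0,3)$, so $V^0(e_4)\le\frac13\cdot\frac{18}2=3$.

**Step 3: the true tail.** Let
$$F(z)=\tfrac{16}5(z_4-z_1)+\tfrac13\big(4\min(z_1,z_2,z_3)-z_1-z_2-z_3\big).$$
(The second term is related to the instability argument in [BDH, §5].) We claim that
$$\int e^F\,d\pi<\infty. \tag{7.1}$$

We have $F(z)=\min_kp^k\cdot z$, where
$$15p^1=(-33,-5,-5,48),\quad15p^2=(-53,15,-5,48),\quad15p^3=(-53,-5,15,48).$$
Put $H(p)=b\cdot p+\frac12|p|^2$ and $\alpha=7/450$. Direct computation gives
$$p^k\cdot\gamma_k=0,\qquad p^k\cdot\gamma_4=\tfrac{16}5,\qquad H(p^1)=-\tfrac{127}{450},\qquad H(p^2)=H(p^3)=-\alpha.$$
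On the face $\{z_4=0\}$ we have $F\le-\frac{16}5z_1+\frac13z_1\le0$.

Let $F_n(z)=-\frac1n\log\sum_ke^{-np^k\cdot z}$. This function is smooth and concave, it converges uniformly to $F$, and $\nabla F_n$ is a convex combination of the $p^k$. Since $H$ is convex,
$$\big(\tfrac12\Delta+b\cdot\nabla\big)e^{F_n}=\big(H(\nabla F_n)+\tfrac12\Delta F_n\big)e^{F_n}\le-\alpha e^{F_n}.$$
Let $\tau$ be the minimum of $t$ and the exit time from a large ball. Itô's formula gives
$$\mathbb E_ze^{\alpha\tau+F_n(Z_\tau)}\le e^{F_n(z)}+\sum_{i=1}^4\mathbb E_z\int_0^\tau e^{\alpha s+F_n(Z_s)}\,\gamma_i\cdot\nabla F_n(Z_s)\,dY_i(s).$$
By Lemma 2.2, $\mathbb E_z[Y_i(s+1)-Y_i(s)]$ is bounded uniformly in $z$ and $s$.

Let $i\le3$. By (F2), for $dY_i$-almost every $s$, only the $i$th coordinate of $Z_s$ vanishes. At such points $\gamma_i\cdot\nabla F_n\to\gamma_i\cdot p^i=0$. So the first three boundary terms tend to zero by dominated convergence. Let $n\to\infty$, and then let the ball grow. By Fatou's lemma,
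$$\mathbb E_ze^{F(Z_t)}\le e^{F(z)-\alpha t}+\tfrac{16}5\,\mathbb E_z\int_0^te^{-\alpha(t-s)}dY_4(s)\le e^{F(z)-\alpha t}+A,$$
with $A$ independent of $z$ and $t$. By stationarity, for every $N$,
$$\int(e^F\wedge N)\,d\pi\le\int\big((e^{F-\alpha t}+A)\wedge N\big)\,d\pi.$$
Letting $t\to\infty$ and then $N\to\infty$ proves (7.1).

**Step 4: conclusion.** Consider the open set $G=\{x\in(0,\infty)^4:F(x)>3.1\}$. By (7.1),
$$\limsup_{\varepsilon\to0}\varepsilon\log\pi^\varepsilon(G)\le-3.1.$$
But $F(e_4)=3.2$, so $e_4\in\overline G$. Appending a short segment to the path in Step 2 shows that $\inf_GV^0\le3$. The conjectured lower bound therefore fails on $G$.

Theorem 2 and (7.1) give $V\ge F$, and in particular $V(e_4)\ge16/5$. For $d>4$, append independent one-dimensional reflecting Brownian motions with drift $-1$. This proves Theorem 3(b). ∎

**Remark 7.1.** For sample paths, the classical formula already fails in the quadrant. Take $a=\mathrm{Id}$, $b=(-1,-1)$, $\gamma_1=(1,2)$ and $\gamma_2=(2,1)$. Then $L^0(0,0)=0$.

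Step 3 with $F=\frac15\min(2z_1-z_2,\,2z_2-z_1)$ gives $\mathbb E_0e^{F(Z_t)}\le e^{-t/10}$. Hence $L(0,0)\ge1/10$. On either open face, Lemma 6.1 gives $L(x,0)=L^0(x,0)=1/10$. Lower semicontinuity of $\mathcal I_T$, applied to constant paths, then shows that $L(0,0)=1/10$.
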